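\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Logarithmic singularities for Coulomb gases on compact surfaces at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a central limit theorem for test functions with logarithmic singularities, for the Coulomb gas on any compact Riemann surface at any temperature, and we determine the exponential moments up to a bounded factor. For the determinantal models on these surfaces, we obtain the exact Fisher--Hartwig asymptotics for all complex exponents of real part larger than $-2$, and the convergence to Gaussian multiplicative chaos for all positive subcritical parameters. On the round sphere, this solves three open problems of Chafa\"i, Garc\'ia-Zelada and Xu.
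\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

Chafa\"i, Garc\'ia-Zelada and Xu \cite[Th.~1.2]{CGX} proved a Central Limit Theorem (CLT) for the spherical ensemble tested against a function with finitely many logarithmic singularities. The fluctuations are of order $\sqrt{\log n}$, and only the weights of the singularities survive in the limit. They left open the cases of other temperatures and other surfaces, as well as Fisher--Hartwig asymptotics and multiplicative chaos.

Our first main result extends their CLT to every temperature and every compact Riemann surface, with singularities that may merge at any speed. It also gives the exponential moments up to a bounded factor. Our second main result identifies this factor for determinantal models, in the whole range of complex exponents. We deduce the convergence to Gaussian multiplicative chaos.

\subsection{Models}

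Let $S$ be a compact connected Riemann surface and $\nu$ a smooth positive area form of mass one. We equip $S$ with the conformal metric of area form $\nu$, with distance $d$ and Laplacian $\Delta$. The Green function $g(p,x)=g_p(x)$ and its regular part $\mathfrak r$ are defined by
\[
\Delta g_p=2\pi(\delta_p-1),\qquad \int g_p\dd\nu=0,\qquad \mathfrak r(p)=\lim_{x\to p}\bigl(g_p(x)-\log d(p,x)\bigr).
\]
The \emph{Coulomb gas} at inverse temperature $\beta>0$ is the law of $(x_1,\dots,x_n)\in S^n$ given by
\begin{equation}\label{eq:gas}
\frac1{Z_n}\exp\Bigl(\beta\sum_{i<j}g(x_i,x_j)\Bigr)\dd\nu(x_1)\cdots\mathrm d\nu(x_n).
\end{equation}

Next, let $\mathcal L$ and $\mathcal F$ be Hermitian holomorphic line bundles, where $\mathcal L$ has positive degree and Chern form $\deg(\mathcal L)\nu$. For $n$ a multiple of $\deg\mathcal L$, let $H_n$ be the space of holomorphic sections of $\mathcal L^{n/\deg\mathcal L}\otimes\mathcal F$. The \emph{Bergman process} is the determinantal process associated with the orthogonal projection onto $H_n$ in $L^2(\nu)$. It has $n+O(1)$ points. This class contains the models of \cite[Sec.~7.1 and 7.2]{CGX}.

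The \emph{spherical ensemble} is the spectrum of $AB^{-1}$, for independent $n\times n$ complex Ginibre matrices $A$ and $B$. It is the gas \eqref{eq:gas} on the round sphere with $\beta=2$. It is also the Bergman process for $\mathcal L=\mathcal O(1)$ and $\mathcal F=\mathcal O(-1)$ with their Fubini--Study metrics.

For all these models we write $L_n=\sum_i\delta_{x_i}$ and $L_n(f)=\sum_if(x_i)$. The test functions with logarithmic singularities at $p_1,\dots,p_k$, of weights $\gamma_1,\dots,\gamma_k$, are
\begin{equation}\label{eq:f}
f=h+\sum_{j=1}^k\gamma_jg_{p_j},\qquad h\text{ smooth on }S.
\end{equation}

\subsection{Notation}
We set $\eps=n^{-1/2}$, and $n$ is always large. The ball of center $p$ and radius $r$ is $B(p,r)$. The constants $c,C>0$ may change from line to line, but they do not depend on $n$ or on points of $S$. Variances and covariances of complex variables are bilinear. We denote by $G$ the Barnes function and by $\gamma_{\mathrm E}$ the Euler constant.

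\subsection{CLT for logarithmic singularities at all temperatures}

\begin{theorem}[CLT and exponential moments : all temperatures]\label{th:beta}
Consider the gas \eqref{eq:gas}, for any $\beta>0$. Let $f$ be as in \eqref{eq:f}, with $h$ and the weights real and fixed. The points $p_j$ may depend on $n$. Set
\[
\sigma_n^2=\frac1\beta\sum_{i,j=1}^k\gamma_i\gamma_j\log\frac1{n^{-1/2}+d(p_i,p_j)}.
\]
\begin{enumerate}
\item[(i)] If $\sigma_n^2\to\infty$, then $(L_n(f)-n\int f\dd\nu)/\sigma_n$ converges in law to $\mathcal N(0,1)$. In particular, for fixed distinct points and nonzero weights,
\[
\frac{L_n(f)-n\int f\dd\nu}{\sqrt{\frac1{2\beta}\log n}}\xrightarrow[n\to\infty]{\mathrm d}\mathcal N(0,\gamma_1^2+\dots+\gamma_k^2).
\]
\item[(ii)] If $\gamma_j>-2$ for all $j$, and if the points of negative weight are at mutual distances at least $n^{-1/2}$, then
\[
C^{-1}\e^{\sigma_n^2/2}\le\E\bigl(\e^{L_n(f)-n\int f\dd\nu}\bigr)\le C\e^{\sigma_n^2/2}.
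\]
\end{enumerate}
\end{theorem}

Theorem \ref{th:beta} is proved in Section \ref{se:beta}. The main theorem of \cite{CGX} is part (i) for the round sphere, $\beta=2$ and fixed points. For fixed distinct points, (ii) says that the moment is of exact order $n^{\sum_j\gamma_j^2/(4\beta)}$. It is infinite as soon as one weight is at most $-2$.

For planar gases at general $\beta$, the CLT is known for smooth test functions \cite{LS,BBNY,Ser}, and the leading order of the maximum of the potential is known \cite{LLZ,Pei}. We are not aware of an earlier pointwise CLT for the potential, or of moment estimates with a bounded error, at general $\beta$.

The proof uses no expansion of the free energy. It compares two estimates on the cost of inserting a dipole in the gas. A variance inequality bounds this cost from below, for every value of the charge. When the charge is that of one particle, moving a particle from one end of the dipole to the other bounds it from above. The two bounds agree up to $O(1)$.

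\subsection{Fisher--Hartwig asymptotics}

\begin{theorem}[Fisher--Hartwig asymptotics : all surfaces and exponents]\label{th:FH}
Consider a Bergman process. Let $f$ be as in \eqref{eq:f}, with complex $h$ and complex weights such that $\Re\gamma_j>-2$. Then
\begin{multline*}
\E\bigl(\e^{L_n(f)-\E L_n(f)}\bigr)=(1+o(1))\exp\Bigl(\frac1{8\pi}\int\nabla h\cdot\nabla h\dd\nu-\frac12\sum_{i<j}\gamma_i\gamma_jg(p_i,p_j)\Bigr)\\
\times\prod_{j=1}^k\frac{(2\pi/\e)^{\gamma_j/4}(\pi n)^{\gamma_j^2/8}}{G(1+\gamma_j/2)}\exp\Bigl(-\frac{\gamma_j^2}4\mathfrak r(p_j)-\frac{\gamma_j}2\Bigl(h(p_j)-\int h\dd\nu\Bigr)\Bigr).
\end{multline*}
For any sequence $\omega_n\to\infty$, this holds uniformly over $h$ in bounded subsets of $C^3$, weights in compact subsets of $\{\Re\gamma>-2\}$, and points such that $\sqrt n\,d(p_i,p_j)\ge\omega_n$ for $i\ne j$.
\end{theorem}

The mean $\E L_n(f)$ is given up to $O(1/n)$ by \eqref{eq:diag} below. By Theorem \ref{th:beta}(ii), the formula fails on the sphere when $\gamma_1,\gamma_2>0$ and $\sqrt n\,d(p_1,p_2)$ is a small constant. The scale in the separation condition is therefore the right one.

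\begin{corollary}[CLT : geometric universality]\label{co:CLT}
For every Bergman process and every fixed real $f$ as in \eqref{eq:f} with distinct points, $(L_n(f)-n\int f\dd\nu)/\sqrt{\frac14\log n}$ converges in law to $\mathcal N(0,\sum_j\gamma_j^2)$.
\end{corollary}

\begin{corollary}[Spherical ensemble]\label{co:sphere}
Let $\varrho$ be half the chordal distance on the unit sphere. Let $\Re\gamma_j>-2$ and $\Gamma=\sum_j\gamma_j$. For distinct points $p_j$,
\[
\E\prod_{j=1}^k\prod_{i=1}^n\varrho(x_i,p_j)^{\gamma_j}\sim\e^{-\frac\Gamma2n-\frac\Gamma4-\frac{\Gamma^2}8}(2\pi)^{\frac\Gamma4}\prod_{i<j}\varrho(p_i,p_j)^{-\frac{\gamma_i\gamma_j}2}\prod_{j=1}^k\frac{n^{\gamma_j^2/8}}{G(1+\gamma_j/2)}.
\]
If moreover $\Re\Gamma<2$, then for distinct $z_j\in\mathbb C$,
\[
\E\prod_{j=1}^k|\det(z_j-AB^{-1})|^{\gamma_j}\sim\frac{n^{\Gamma^2/8}}{G(1-\Gamma/2)}\prod_{i<j}|z_i-z_j|^{-\frac{\gamma_i\gamma_j}2}\prod_{j=1}^k\frac{n^{\gamma_j^2/8}(1+|z_j|^2)^{\frac{n\gamma_j}2-\frac{\gamma_j^2}4}}{G(1+\gamma_j/2)}.
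\]
Both formulas are locally uniform in the points and the exponents.
\end{corollary}

Theorem \ref{th:FH} and its corollaries are proved in Section \ref{se:FH}. Corollary \ref{co:sphere} solves Open problems 1.11 and 1.12 of \cite{CGX}, and Corollary \ref{co:CLT} confirms the heuristics of \cite[Sec.~7]{CGX}.

For smooth test functions we refer to \cite{RV,Berman}. Webb and Wong \cite{WW} treated one singularity with $\Re\gamma>-2$ for the Ginibre ensemble. The closest work is that of Bourgade, Dubach, Hartung and Keles \cite{BDHK} on random normal matrices. They allow several singularities at distances at least $n^{-1/2+\kappa}$, with nonnegative exponents. They note that their proof extends to a complex neighborhood of such exponents, and they expect the range $\Re\gamma_j>-2$. Their model has a boundary and their error term is polynomially small, so Theorem \ref{th:FH} does not contain their result. Like them and \cite{BF}, we isolate each singularity and evaluate its contribution in a solvable model; localization of this kind goes back to \cite{Basor}. In place of Ward identities we use an explicit inverse of the Toeplitz operator, which exists for all complex exponents.

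\subsection{Gaussian multiplicative chaos}

Let $\mathsf X$ be the centered Gaussian field on $S$ with covariance $-\frac12g$, and let $\mathsf X_s=\e^{s\Delta}\mathsf X$. For $0<\gamma<2\sqrt2$, the measures $\e^{\gamma\mathsf X_s-\frac{\gamma^2}2\Var\mathsf X_s}\nu$ converge in probability, as $s\to0$, to a nontrivial measure $\mathrm{GMC}_\gamma$, see \cite{Beres,Shamov}.

\begin{theorem}[Multiplicative chaos]\label{th:GMC}
For every Bergman process and every $0<\gamma<2\sqrt2$, for the weak topology,
\[
\frac{\e^{\gamma L_n(g_x)}}{\E(\e^{\gamma L_n(g_x)})}\dd\nu(x)\xrightarrow[n\to\infty]{\mathrm d}\mathrm{GMC}_\gamma.
\]
\end{theorem}

Theorem \ref{th:GMC} is proved in Section \ref{se:GMC}. It solves Open problem 1.13 of \cite{CGX}, which asks for $\gamma<2$ on the round sphere. Planar analogues are in \cite{BDHK,CL}.

\section{Known properties of the models}

\subsection{Green function}
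In a holomorphic chart, $g(z,w)-\log|z-w|$ is smooth. Hence $\e^{2g}$ is smooth on $S\times S$ and comparable to $d^2$, and the derivatives of $g$ of order $j\ge1$ are $O(d^{-j})$. The function $g_p-\log d(p,\cdot)$ is Lipschitz, uniformly in $p$. Off the diagonal,
\begin{equation}\label{eq:schiffer}
\partial_z\partial_{\bar w}g(z,w)=c\sum_a\alpha_a(z)\overline{\alpha_a(w)},
\end{equation}
where $c>0$ and $(\alpha_a\dd z)$ is an orthonormal basis of the holomorphic differentials. This classical formula expresses the Hodge decomposition, see \cite{SS}. The sum is empty in genus zero.

By a \emph{chart at $x$} we mean a holomorphic coordinate centered at $x$ in which the metric is $(1+O(|z|))|\mathrm dz|^2$, uniformly in $x$. In such a chart, $g_y+C|z|^2$ is subharmonic for every $y$.

\subsection{Concentration}
Let $W_1$ be the Kantorovich distance. By \cite[Th.~1.1]{GZ}, the gas \eqref{eq:gas} satisfies
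\begin{equation}\label{eq:conc}
\P\bigl(W_1(L_n/n,\nu)\ge r\bigr)\le\exp(-cn^2r^2+Cn\log n),\qquad r\geq0.
\end{equation}

\subsection{Bergman kernel}
Let $K_n$ be the kernel, with respect to $\nu$, of the projection onto $H_n$. We use three results from \cite{DLM}, \cite[Ch.~4]{MMbook} and \cite{MM}. First, for a smooth function $b$,
\begin{equation}\label{eq:diag}
K_n(x,x)=n+b(x)+O(1/n),\qquad\text{so that}\qquad\E L_n(f)=\int(n+b)f\dd\nu+O(1/n).
\end{equation}
Second,
\begin{equation}\label{eq:decay}
|K_n(x,y)|\le Cn\e^{-c\sqrt n\,d(x,y)}.
\end{equation}
Third, in normal coordinates at $p$ and suitable unitary frames, uniformly in $p$ and for $|\zeta|,|\zeta'|\le c\sqrt n$,
\begin{equation}\label{eq:ginibre}
\tfrac1nK_n(\eps\zeta,\eps\zeta')=\e^{\pi\zeta\overline{\zeta'}-\frac\pi2|\zeta|^2-\frac\pi2|\zeta'|^2}+O\bigl(\eps(1+|\zeta|+|\zeta'|)^C\e^{-c|\zeta-\zeta'|}\bigr)+O(n^{-\infty}).
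\end{equation}
Taking $\zeta'=0$ and using \eqref{eq:decay}, we get on $S\times S$
\begin{equation}\label{eq:modulus}
|K_n|^2=n^2\e^{-\pi nd^2}+O(n^{3/2}\e^{-c\sqrt n\,d}).
\end{equation}

\subsection{Heat kernel}
For bounded $s$, the kernel $\mathsf p_s$ of $P_s=\e^{s\Delta}$ satisfies the standard estimates \cite{Chavel,LY}
\begin{equation}\label{eq:heat}
\mathsf p_s=\frac{\e^{-d^2/(4s)}}{4\pi s}+O(\e^{-cd^2/s}),\qquad|\nabla\mathsf p_s|\le Cs^{-3/2}\e^{-cd^2/s}.
\end{equation}
Set $g^{(s)}(p,q)=P_sg_p(q)$. Since $\partial_sg^{(s)}=2\pi(\mathsf p_s-1)$, it follows that
\begin{equation}\label{eq:gs}
g^{(s)}=g+\frac12\int_{d^2/(4s)}^\infty\frac{\e^{-u}}u\dd u+O(s)=\log(d+\sqrt s)+O(1),\qquad|\nabla P_sg_p|\le\frac C{d(p,\cdot)+\sqrt s}.
\end{equation}
In particular, $g^{(s)}(p,p)=\mathfrak r(p)+\frac12(\log(4s)-\gamma_{\mathrm E})+O(s)$.

\subsection{One singularity on the round sphere}
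On the round sphere, $g=\log\varrho+\frac12$ and $\mathfrak r=\frac12(1+\log\pi)$. For the spherical ensemble and $\Re\gamma>-2$, Kostlan's observation gives, see \cite[Lem.~4.1 and its proof]{CGX},
\begin{equation}\label{eq:kostlan}
\E\bigl(\e^{\gamma L_n(g_p)}\bigr)=\prod_{j=1}^n\e^{\gamma/2}\Bigl(1+\frac\gamma{2j}\Bigr)^{-j},\qquad\E L_n(g_p)=0,\qquad\Var L_n(g_p)=\frac14\sum_{j=1}^n\frac1j.
\end{equation}

\section{All temperatures : proof of Theorem \ref{th:beta}}\label{se:beta}

We first smooth the Green function at scale $\eps$. Fix a smooth convex $\chi$, equal to $0$ on $(-\infty,-1]$ and to the identity on $[1,\infty)$. Set $g^\eps=\log(a\eps)+\chi(g-\log(a\eps))$, with $a>0$ a small constant. This function is symmetric and smooth, and
\begin{equation}\label{eq:geps}
g^\eps\ge g,\qquad g^\eps=g\ \text{ where }d\ge\eps,\qquad g^\eps=\log(\eps+d)+O(1),\qquad|\nabla^jg^\eps|\le\frac{C}{(\eps+d)^j}\quad(j=1,2).
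\end{equation}
For a signed measure $m$ on $S$ of total variation at most $M$, define
\[
u_m=\int g_p^\eps\dd m(p),\qquad\mathrm d\P_m\propto\e^{\beta L_n(u_m)}\dd\P,\qquad\Psi(p)=L_n(g_p^\eps).
\]
Thus $\P_m$ is the gas in the presence of the extra charge $m$, and $L_n(u_m)=\int\Psi\dd m$. By \eqref{eq:geps},
\begin{equation}\label{eq:um}
|u_m|\le C\log n,\qquad|\nabla u_m|\le C/\eps,\qquad\int|\Delta u_m|\dd\nu\le C.
\end{equation}
In this section the constants may depend on $\beta$ and $M$, but not on $m$. The theorem comes from the fact that the gas screens $m$ up to a bounded error, at every point.

\begin{proposition}[Screening]\label{pr:screen}
For all $p\in S$, we have $|\E_m\Psi(p)+u_m(p)|\le C$.
\end{proposition}

We prove the theorem and the proposition first, using four lemmas which are proved in Section \ref{ss:lemmas}.

\subsection{From screening to the theorem}
Take $\beta m=\sum_j\gamma_j\delta_{p_j}+\frac1{2\pi}(\Delta h)\nu$. Then
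\[
f-\int f\dd\nu=\beta u_m+w,\qquad w=\beta\int(g_p-g_p^\eps)\dd m(p),\qquad\int|w|\dd\nu\le C\eps^2.
\]
By \eqref{eq:geps}, $-\beta\int u_m\dd m=\sigma_n^2+O(1)$. For $|t|\le1$, Proposition \ref{pr:screen} applied to $tm$ gives
\[
\frac{\mathrm d}{\mathrm dt}\log\E\bigl(\e^{t\beta L_n(u_m)}\bigr)=\beta\int\E_{tm}\Psi\dd m=t\sigma_n^2+O(1).
\]
Therefore
\begin{equation}\label{eq:laplace}
\log\E\bigl(\e^{t\beta L_n(u_m)}\bigr)=\tfrac12t^2\sigma_n^2+O(|t|),\qquad|t|\le1.
\end{equation}
Taking $t=s/\sigma_n$ shows that $\beta L_n(u_m)/\sigma_n$ converges to $\mathcal N(0,1)$ when $\sigma_n^2\to\infty$. By Lemma \ref{le:density}, $\E|L_n(w)|\le C$. This proves (i).

For (ii), by \eqref{eq:laplace} at $t=1$, it remains to bound $\E_m(\e^{L_n(w)})$ above and below. The lower bound follows from Jensen's inequality and $\E_m|L_n(w)|\le C$. For the upper bound, note that
\[
w\le C\eps^2+w_1,\qquad w_1=\sum_{\gamma_j<0}|\gamma_j|(g_{p_j}^\eps-g_{p_j})\ge0.
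\]
The assumptions on the negative weights give $n\int w_1\e^{w_1}\dd\nu\le C$, so Lemma \ref{le:density} applies to the law $\P_{m,w_1}\propto\e^{L_n(w_1)}\P_m$. By Jensen's inequality,
\[
\log\E_m\bigl(\e^{L_n(w_1)}\bigr)=-\log\E_{m,w_1}\bigl(\e^{-L_n(w_1)}\bigr)\le\E_{m,w_1}L_n(w_1)\le Cn\int w_1\e^{w_1}\dd\nu\le C.
\]
This proves (ii). \qed

\subsection{Proof of Proposition \ref{pr:screen}}
Fix $p,q\in S$, and set
\[
\ell=\log\Bigl(1+\frac{d(p,q)}\eps\Bigr),\qquad\varphi(t)=\log\E_m\bigl(\e^{t\beta(\Psi(q)-\Psi(p))}\bigr).
\]
Lemma \ref{le:variance}, applied to $m+t(\delta_q-\delta_p)$, gives $\varphi''(t)\ge2\beta\ell-C$ on $[0,1]$. Together with Lemma \ref{le:transfer}, this yields
\[
\varphi'(0)+\beta\ell-C\le\varphi(1)\le\beta\ell+\beta\bigl(u_m(p)-u_m(q)\bigr)+C.
\]
The terms $\beta\ell$ cancel. Since $\varphi'(0)=\beta\E_m(\Psi(q)-\Psi(p))$ and $p,q$ are arbitrary, the function $\E_m\Psi+u_m$ has bounded oscillation on $S$. Its $\nu$-integral is bounded, because $\int g_x^\eps\dd\nu=O(\eps^2)$. \qed

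\subsection{Lemmas for the density, the field and the dipole}\label{ss:lemmas}

For each particle $x_i$, define
\[
U_i=\sum_{j\ne i}g_{x_j},\qquad\Psi_i=\sum_{j\ne i}g_{x_j}^\eps,\qquad D_i=\sup_{B(x_i,5\eps)}U_i-U_i(x_i)\ge0.
\]
We start with two deterministic facts. The first is that, for a constant $A$ and all $x\in S$,
\begin{equation}\label{eq:submean}
\e^{\beta U_i(x)}\le\e^{\beta\Psi_i(x)}\le Cn\int_{B(x,A\eps)}\e^{\beta U_i}\dd\nu.
\end{equation}
To see this, let $\lambda$ be the uniform law on the disc $|z|<A\eps/2$ in a chart at $x$. We claim that $g^\eps(x,y)\le\int g_y\dd\lambda+C\eps^2$ for all $y$. If $d(x,y)\ge\eps$, this is the submean inequality. If $d(x,y)<\eps$, then $g^\eps(x,y)\le\log\eps+C'$ and $\int g_y\dd\lambda\ge\log(A\eps)-C'$, with $C'$ independent of $A$, so the claim holds for large $A$. Summing over $y=x_j$ and applying Jensen's inequality gives \eqref{eq:submean}.

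The second fact is
\begin{equation}\label{eq:local}
L_n(B(x_i,3\eps))\le C(1+D_i),\qquad\sup_{B(x_i,\eps)}|\nabla\Psi|\le C\eps^{-1}(1+D_i).
\end{equation}
In a chart at $x_i$, the function $U_i+Cn|z|^2$ is subharmonic, and on $\{|z|\le4\eps\}$ it exceeds its central value by at most $D_i+C$. Jensen's formula gives the first bound. The submean inequality gives $n\int_{B(x_i,3\eps)}|U_i-U_i(x_i)|\dd\nu\le C(1+D_i)$. On $B(x_i,2\eps)$, only the particles of $B(x_i,3\eps)$ contribute to $\Psi-U_i$ and to $\Delta\Psi+2\pi n$. On this ball, the average of $|\Psi-U_i(x_i)-\log\eps|$ is thus at most $C(1+D_i)$, and $|\Delta\Psi|\le Cn(1+D_i)$. The interior gradient estimate for the Poisson equation gives the second bound.

The next lemma combines subharmonicity with the conditional law of one particle, an idea used for planar gases by Ameur \cite{Ameur} and Thoma \cite{Thoma1,Thoma2}. The planar density bound is due to Thoma.

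\begin{lemma}[Density]\label{le:density}
Let $w\ge0$ be such that $n\int_{B(p,\eps)}\e^w\dd\nu\le M$ for all $p$. Under $\P_{m,w}\propto\e^{L_n(w)}\P_m$, the intensity of $L_n$ is at most $Cn\e^w\nu$, and for all $p$,
\begin{equation}\label{eq:Dmoment}
\E_{m,w}\sum_i\mathbf 1_{x_i\in B(p,\eps)}\e^{\beta D_i}\le C.
\end{equation}
\end{lemma}

\begin{proof}
Given the other particles, $x_i$ has law $\pi_i\propto\e^{\beta U_i}W\nu$, where $W=\e^{\beta u_m+w}$. Let $B=B(p,\eps)$ and $B'=B(p,(A+6)\eps)$. By \eqref{eq:um} and $w\ge0$, we have $n\int_BW\dd\nu\le C\inf_{B'}W$ and $W(p)\le C\e^{w(p)}\inf_{B'}W$. By \eqref{eq:submean}, $\e^{\beta U_i}\le Cn\int_{B'}\e^{\beta U_i}\dd\nu$ on $B(p,6\eps)$. Therefore
\[
\int_B\e^{\beta D_i}\dd\pi_i\le C\pi_i(B'),\qquad\frac{\mathrm d\pi_i}{\mathrm d\nu}(p)\le Cn\e^{w(p)}\pi_i(B').
\]
Let $N=\sup_p\E_{m,w}L_n(B(p,\eps))$. Summing over $i$ and covering $B'$ by balls of radius $\eps$ gives both assertions, with constant $CN$. By \eqref{eq:local}, $L_n(B)^2\le C\sum_i\mathbf 1_{x_i\in B}\e^{\beta D_i}$. Hence $N^2\le CN$, and $N$ is bounded.
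\end{proof}

We now control the field away from the particles, by Bernstein's method for gradient estimates. For planar gases, local laws at the microscopic scale were obtained by a different method in \cite{AS}.

\begin{lemma}[Field]\label{le:field}
For all $p$, we have $\E_m|\nabla\Psi(p)|\le C\sqrt n$. Moreover, there is a constant $K$ such that $\P_m(\mathcal G_p)\ge\frac12$, where $\mathcal G_p$ is the event that some particle $x_i\in B(p,K\eps)$ satisfies $\Psi(x_i)\le\Psi(p)+K$.
\end{lemma}

\begin{proof}
\emph{Step 1. A rough bound.} Consider the event $\Omega$ on which $\max_iD_i\le C\log n$ and $W_1(L_n/n,\nu)\le n^{-1/4}$. By \eqref{eq:Dmoment}, \eqref{eq:conc} and $\mathrm d\P_m/\mathrm d\P\le\e^{Cn\log n}$, we have $\P_m(\Omega^c)\le n^{-2}$ for large $C$. On $\Omega$, each ball of radius $\eps$ contains at most $C\log n$ particles, by \eqref{eq:local}.

Let $r=n^{-1/10}$, and define $g^r$ like $g^\eps$. The function $y\mapsto\nabla_x(g^\eps-g^r)(x,y)$ is supported in $B(x,r)$ and bounded by $C/(\eps+d)$. The function $y\mapsto\nabla_xg^r(x,y)$ is $Cr^{-2}$-Lipschitz and has $\nu$-integral $O(r)$. On $\Omega$, it follows that
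\[
\sup_S|\nabla\Psi|\le Cnr\log n+Cn^{3/4}r^{-2}=o(n).
\]

\emph{Step 2. Maximum principle.} We work on $\Omega$. At distance more than $\eps$ from all the particles, $\Delta\Psi=-2\pi n$. There, if $\kappa$ is the Gauss curvature, Bochner's formula and Step 1 give
\[
\tfrac12\Delta|\nabla\Psi|^2=|\nabla^2\Psi|^2+\kappa|\nabla\Psi|^2\ge2\pi^2n^2-o(n^2).
\]
For a small constant $c_1>0$, the smooth function $|\nabla\Psi|^2-c_1n^2\e^{2g_p}$ thus has positive Laplacian in this region. Its maximum on $S$ is then attained at a point $x^*$ within distance $\eps$ of some particle $x_i$. Comparing the values at $p$ and $x^*$, and using \eqref{eq:local}, we get
\[
|\nabla\Psi(p)|^2+cn^2d(p,x^*)^2\le Cn(1+D_i)^2.
\]
So for every $p$ there is $i$ such that $\eps|\nabla\Psi(p)|+d(p,x_i)/\eps\le C_1(1+D_i)$. Define
\[
\Xi(p)=\max_j\Bigl(1+D_j-\frac{d(p,x_j)}{2C_1\eps}\Bigr).
\]
For the above index, $\Xi(p)\ge\frac12(1+D_i)$. Hence, on $\Omega$ and for all $p$,
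\begin{equation}\label{eq:Xi}
\eps|\nabla\Psi(p)|+\min_jd(p,x_j)/\eps\le2C_1\Xi(p).
\end{equation}

\emph{Step 3. Conclusion.} Bounding the maximum by a sum, and adding \eqref{eq:Dmoment} over a covering of $S$ of bounded multiplicity, we get $\E_m(\e^{\beta\Xi(p)})\le C$. Since $|\nabla\Psi|\le Cn^{3/2}$ always, the first assertion follows. Choose $K'$ such that $\Omega\cap\{\Xi(p)\le K'\}$ has probability at least $\frac12$. On this event, \eqref{eq:Xi} provides a particle in $B(p,C\eps)$. As $\Xi$ is Lipschitz with constant $1/(2C_1\eps)$, \eqref{eq:Xi} also gives $|\nabla\Psi|=O(1/\eps)$ on this ball.
\end{proof}

The next lemma starts from a Cram\'er--Rao or Bogoliubov inequality, as in \cite{Mermin}. The second variation of the energy is then bounded by adding the one along the rotated vector field, as in the Bochner--Kodaira identity.

\begin{lemma}[Variance of a dipole]\label{le:variance}
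For all $p,q$, with $\ell=\log(1+d(p,q)/\eps)$,
\[
\Var_m\bigl(\Psi(q)-\Psi(p)\bigr)\ge\frac{2\ell}\beta-C.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Integration by parts.} Write $\e^{-\mathcal H}$ for the density of $\P_m$ on the K\"ahler manifold $S^n$. To a smooth vector field $v$ on $S$, associate the field $V=(v(x_1),\dots,v(x_n))$ on $S^n$ and the function $W_V=\operatorname{div}V-V\mathcal H$. Since $V$ moves all the particles by the same flow, $W_V$ and $VW_V$ are bounded near the diagonals. We may therefore integrate by parts:
\[
\E_m(VF)=-\E_m(FW_V)
\]
whenever $F$ is smooth off the diagonals and $F,VF$ are bounded. Take $F=W_V$. Then use $\E_m((\nabla_VV)\mathcal H)=\E_m\operatorname{div}(\nabla_VV)$ and the identity $\operatorname{div}(\nabla_VV)-V\operatorname{div}V=\operatorname{Ric}(V,V)+\tr(\nabla V\circ\nabla V)$. This gives
\[
\E_m(W_V^2)=\E_m\bigl(\operatorname{Hess}\mathcal H(V,V)+\operatorname{Ric}(V,V)+\tr(\nabla V\circ\nabla V)\bigr).
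\]

\emph{Step 2. Rotation.} We add the same identity for $JV$, where $J$ is the complex structure. In holomorphic coordinates, with $v_i=v(x_i)$,
\[
\operatorname{Hess}\mathcal H(V,V)+\operatorname{Hess}\mathcal H(JV,JV)=4\sum_{i,j}\partial_{z_i}\partial_{\bar z_j}\mathcal H\;v_i\overline{v_j}.
\]
The $i$-th diagonal term is $\beta(2\pi(n-1)-\Delta u_m(x_i))|v(x_i)|^2$. By \eqref{eq:schiffer}, the off-diagonal terms add up to
\[
-4c\beta\sum_a\Bigl(\Bigl|\sum_i\alpha_a(x_i)v_i\Bigr|^2-\sum_i|\alpha_a(x_i)v_i|^2\Bigr)\le C\sum_i|v(x_i)|^2.
\]
Since $\E_m(W_{JV}^2)\ge0$, we obtain
\begin{equation}\label{eq:kohn}
\E_m(W_V^2)\le2\pi\beta n\,\E_mL_n(|v|^2)+C\,\E_mL_n\bigl((1+|\Delta u_m|)|v|^2+|\nabla v|^2\bigr).
\end{equation}

\emph{Step 3. Choice of the field.} Let $u=g_q^\eps-g_p^\eps$, so that $\Psi(q)-\Psi(p)=L_n(u)$, and take $v=\nabla u/(2\pi\beta n)$. We have $|\nabla u|^2\le Cn$ and $\int|\nabla^2u|^2\dd\nu\le Cn$. By Lemma \ref{le:density} and \eqref{eq:um}, the last term of \eqref{eq:kohn} is bounded. Expanding $\E_m((L_n(u)-\E_mL_n(u)+W_V)^2)\ge0$ then gives
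\[
\Var_mL_n(u)\ge2\E_m(VL_n(u))-\E_m(W_V^2)\ge\frac{\E_mL_n(|\nabla u|^2)}{2\pi\beta n}-C.
\]
Let $\Phi=\sum_ig_{x_i}$. By Lemma \ref{le:density}, $\E_m|\nabla(\Phi-\Psi)(x)|\le Cn\int_{B(x,\eps)}d(x,\cdot)^{-1}\dd\nu\le C\sqrt n$. By Lemma \ref{le:field}, $\E_m|\nabla\Phi(x)|\le C\sqrt n$. Since $\Delta\Phi=2\pi(L_n-n)$,
\[
\Bigl|\E_mL_n(|\nabla u|^2)-n\int|\nabla u|^2\dd\nu\Bigr|\le C\sqrt n\int\bigl|\nabla|\nabla u|^2\bigr|\dd\nu\le Cn.
\]
Finally, for any $x,y$, replacing $g_y^\eps$ by $g_y$ changes $\int\nabla g_x^\eps\cdot\nabla g_y^\eps\dd\nu$ by $O(1)$. This integral thus equals $-2\pi\log(\eps+d(x,y))+O(1)$. Hence $\int|\nabla u|^2\dd\nu=4\pi\ell+O(1)$, and the lemma follows.
\end{proof}

\begin{lemma}[Transfer of one particle]\label{le:transfer}
For all $p,q$, with $\ell$ as above,
\[
\E_m\bigl(\e^{\beta(\Psi(q)-\Psi(p))}\bigr)\le C\e^{\beta\ell+\beta(u_m(p)-u_m(q))}.
\]
\end{lemma}

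\begin{proof}
Lemma \ref{le:field}, applied to $m+\delta_q-\delta_p$, shows that the left side is at most $2\E_m(\mathbf 1_{\mathcal G_p}\e^{\beta(\Psi(q)-\Psi(p))})$. Let $B_p=B(p,K\eps)$ and $B_q=B(q,A\eps)$. On $\mathcal G_p$ there is a particle $x_i\in B_p$ such that, by \eqref{eq:geps},
\[
\Psi(p)\ge\Psi(x_i)-K\ge U_i(x_i)+\log\eps-C,\qquad\Psi(q)\le\Psi_i(q)+\ell+\log\eps+C.
\]
With \eqref{eq:submean}, this gives
\[
\mathbf 1_{\mathcal G_p}\e^{\beta(\Psi(q)-\Psi(p))}\le C\e^{\beta\ell}\sum_i\mathbf 1_{x_i\in B_p}\e^{-\beta U_i(x_i)}\,n\int_{B_q}\e^{\beta U_i}\dd\nu.
\]
Let $\pi_i$ be the law of $x_i$ given the other particles. By \eqref{eq:um}, the conditional expectation of the $i$-th term is
\[
\frac{n\int_{B_p}\e^{\beta u_m}\dd\nu\int_{B_q}\e^{\beta U_i}\dd\nu}{\int_S\e^{\beta(U_i+u_m)}\dd\nu}\le C\e^{\beta(u_m(p)-u_m(q))}\pi_i(B_q).
\]
It remains to note that $\E_m\sum_i\pi_i(B_q)=\E_mL_n(B_q)\le C$, by Lemma \ref{le:density}.
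\end{proof}

\section{Fisher--Hartwig asymptotics : proof of Theorem \ref{th:FH} and Corollaries \ref{co:CLT} and \ref{co:sphere}}\label{se:FH}

We work at the microscopic scale, with distance $\delta=\sqrt n\,d$ and measure $\nu_n=n\nu$. Kernels are taken with respect to $\nu_n$, so the projection $\Pi$ onto $H_n$ has kernel $K_n/n$. Set
\[
\Theta_n(f)=\E\bigl(\e^{L_n(f)}\bigr)\exp\bigl(-\E L_n(f)-\tfrac12\Var L_n(f)\bigr).
\]
For $R\ge1$, a complex Lipschitz function $\phi$ is called \emph{$(M,R)$-slow} if, for some nonempty set $\mathcal P$ of at most $M$ points, its gradient for the metric $\delta$ satisfies
\[
|\nabla\phi|\le a:=\frac M{R+\delta(\cdot,\mathcal P)}\qquad\text{almost everywhere.}
\]
The proof relies on Lemmas \ref{le:szego} and \ref{le:cov}, which are proved in Section \ref{ss:lemmas2}.

\subsection{Contribution of the singularities}
We show that
\begin{equation}\label{eq:Theta}
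\Theta_n(f)=\prod_{j=1}^k\psi(\gamma_j)+o(1),\qquad\psi(\gamma)=\frac{(2\pi/\e)^{\gamma/4}\e^{-(1+\gamma_{\mathrm E})\gamma^2/8}}{G(1+\gamma/2)}.
\end{equation}
For the spherical ensemble and $f=\gamma g_p$, this follows from \eqref{eq:kostlan} and the Weierstrass product of $G$:
\begin{equation}\label{eq:Thetasphere}
\Theta_n(\gamma g_p)=\prod_{j=1}^n\Bigl(1+\frac\gamma{2j}\Bigr)^{-j}\e^{\frac\gamma2-\frac{\gamma^2}{8j}}\xrightarrow[n\to\infty]{}\psi(\gamma)\ne0.
\end{equation}

In general, to obtain the uniformity, we let all the data depend on $n$ and pass to a subsequence along which the weights converge. We denote the limits by $\gamma_j$ again. Fix a large $R$ and write
\begin{equation}\label{eq:split}
f=\phi+w,\qquad w=-\sum_j\gamma_j\log_+\frac R{\delta(\cdot,p_j)}.
\end{equation}
For $n\ge R^2$, the function $\phi$ is $(M,R)$-slow, with $M$ independent of $R$. Lemma \ref{le:szego} gives $\Theta_n(f)=(1+O(1/R))\Lambda_n$, where
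\begin{equation}\label{eq:Lambda}
\Lambda_n=\det\bigl(1+(\e^w-1)Q_\phi\bigr)\exp\bigl(-\E L_n(w)-\tfrac12\Var L_n(w)-\Cov(L_n(\phi),L_n(w))\bigr).
\end{equation}
We claim that $\Lambda_n\to\prod_j\lambda_R(\gamma_j)$, for a function $\lambda_R$ which depends only on $R$.

Use normal coordinates $\eps\zeta$ at $p_j$. Locally uniformly in $\zeta$, the measure $\nu_n$ tends to Lebesgue measure, and $\Pi$ tends to the kernel in \eqref{eq:ginibre}. The other singularities escape to infinity, so
\[
\phi(\eps\zeta)-\phi(\eps\zeta')\longrightarrow\gamma_j\log\frac{\max(|\zeta|,R)}{\max(|\zeta'|,R)}.
\]
The series \eqref{eq:Q} for $Q_\phi$ is dominated by a geometric one. Each of its terms is an iterated integral of the kernels $\Pi$ and $Y$. These are $O(\e^{-c\delta})$ and involve $\phi$ only through its increments. By dominated convergence, $Q_\phi(\eps\zeta,\eps\zeta')$ tends to a kernel which depends only on $\gamma_j$ and $R$. Moreover $Q_\phi(x,y)\to0$ when $x$ and $y$ stay at bounded $\delta$-distance from two different singularities.

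The Fredholm series \eqref{eq:fredholm} is dominated thanks to Hadamard's inequality, because $Q_\phi$ is bounded and $|\zeta|^{\Re\gamma_j}$ is locally integrable. It therefore converges to a product of $k$ Fredholm determinants, the $j$-th of which depends only on $\gamma_j$ and $R$. In the same way, the three terms in the exponential of \eqref{eq:Lambda} converge to sums of such local contributions, by \eqref{eq:covformula} and dominated convergence. This proves the claim.

Applying the claim to \eqref{eq:Thetasphere} gives $\lambda_R(\gamma_j)=(1+O(1/R))\psi(\gamma_j)$. Letting $n\to\infty$ and then $R\to\infty$ proves \eqref{eq:Theta}.

\subsection{Proof of Theorem \ref{th:FH}}
Lemma \ref{le:cov} and \eqref{eq:gs} give
\[
\Var L_n(g_p)=\tfrac14\bigl(\log(\pi n)+1+\gamma_{\mathrm E}\bigr)-\tfrac12\mathfrak r(p)+o(1).
\]
They also give $\Cov(L_n(g_p),L_n(g_q))=-\frac12g(p,q)+o(1)$ when $\sqrt n\,d(p,q)\to\infty$. With the last two formulas of Lemma \ref{le:cov}, this determines $\Var L_n(f)$ up to $o(1)$. The theorem follows by multiplying \eqref{eq:Theta} by $\exp(\frac12\Var L_n(f))$. \qed

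\subsection{Proof of the corollaries}
For Corollary \ref{co:CLT}, apply Theorem \ref{th:FH} to $\mathrm itf/\sqrt{\frac14\log n}$ with $t\in\mathbb R$, and use \eqref{eq:diag}.

The first formula of Corollary \ref{co:sphere} is the case $h=0$, since $g=\log\varrho+\frac12$, $\mathfrak r=\frac12(1+\log\pi)$ and $\E L_n(g_p)=0$. For the second, use
\[
|z-x|=\frac{\varrho(z,x)}{\varrho(z,\infty)\varrho(x,\infty)},\qquad\varrho(z,\infty)=(1+|z|^2)^{-1/2},
\]
and apply the first formula to $z_1,\dots,z_k,\infty$ with weights $\gamma_1,\dots,\gamma_k,-\Gamma$, whose sum is zero. \qed

\subsection{Lemmas for slow symbols and covariances}\label{ss:lemmas2}

\begin{lemma}[Szeg\H o estimate]\label{le:szego}
For every $M$ there are $R_0,c,C$ with the following property. If $R\ge R_0$ and $\phi$ is $(M,R)$-slow, then $|\Theta_n(\phi)-1|\le C/R$. Moreover, with $Y=\e^\phi\Pi\e^{-\phi}-\Pi$, the series
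\begin{equation}\label{eq:Q}
Q_\phi=\Pi+(1-\Pi)Z,\qquad Z=\sum_{l\ge1}(-1)^{l-1}(Y\Pi)^l,
\end{equation}
converges geometrically, and $|Q_\phi|\le C\e^{-c\delta}$. Finally, whenever $\e^w$ is integrable,
\begin{equation}\label{eq:fredholm}
\frac{\E(\e^{L_n(\phi+w)})}{\E(\e^{L_n(\phi)})}=\det\bigl(1+(\e^w-1)Q_\phi\bigr)=\sum_{l\ge0}\frac1{l!}\int\det[Q_\phi(y_i,y_j)]_{i,j\le l}\prod_{i=1}^l(\e^{w(y_i)}-1)\dd\nu_n(y_i).
\end{equation}
\end{lemma}

\begin{proof}
Write $T\prec a^j$ if the kernel of $T$ satisfies $|T(x,y)|\le Ca(x)^j\e^{-c\delta(x,y)}$. We have $a(y)\le a(x)(1+\delta(x,y))$, and $\int\e^{-c\delta(x,\cdot)}\dd\nu_n$ is bounded for every $c>0$. So $T\prec a^j$ and $T'\prec a^{j'}$ imply $TT'\prec a^{j+j'}$. Note that
\[
Y(x,y)=(\e^{\phi(x)-\phi(y)}-1)\Pi(x,y),\qquad|\phi(x)-\phi(y)|\le\min\Bigl(\frac MR\delta,\ a(x)\delta(1+\delta)\Bigr).
\]
For $R_0$ large, \eqref{eq:decay} therefore gives
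\[
\Pi\prec1,\qquad[\phi,\Pi]\prec a,\qquad Y\prec a,\qquad Y-[\phi,\Pi]\prec a^2.
\]
In particular $|Y\Pi|\le CR^{-1}\e^{-2c\delta}$ for some $c>0$. By the triangle inequality, $|(Y\Pi)^l|\le(C'/R)^l\e^{-c\delta}$ for all $l\geq1$. So \eqref{eq:Q} converges for $R_0$ large, and $Z\prec1$.

By Andr\'eief's identity, $\E(\e^{L_n(\phi)})$ is the determinant of $T_\phi=\Pi\e^\phi\Pi$ on $H_n$. Since $T_\phi T_{-\phi}=\Pi+\Pi Y\Pi$, the operator $T_\phi$ is invertible on $H_n$, and
\[
\e^\phi\Pi T_\phi^{-1}\Pi=(\Pi+Y)\Pi\sum_{l\ge0}(-Y\Pi)^l=Q_\phi.
\]
As $T_{\phi+w}=T_\phi+\Pi(\e^w-1)\e^\phi\Pi$, we get \eqref{eq:fredholm}.

Now apply all this to $t\phi$, for $0\le t\le1$. The identity $Z=Y\Pi-(Y\Pi)^2+(Y\Pi)^2Z$ shows that $Z-t[\phi,\Pi]\Pi\prec a^2$. Also $\Pi\phi(1-\Pi)=-[\phi,\Pi](1-\Pi)\prec a$. Using $Z=Z\Pi$, we obtain
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\log\det T_{t\phi}=\tr(\phi Q_{t\phi})&=\tr(\phi\Pi)+\tr\bigl(\Pi\phi(1-\Pi)Z\bigr)\\
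&=\tr(\phi\Pi)+t\tr\bigl(\Pi\phi(1-\Pi)\phi\Pi\bigr)+O\Bigl(\int a^3\dd\nu_n\Bigr).
\end{align*}
The two traces on the last line are $\E L_n(\phi)$ and $\Var L_n(\phi)$, and $\int a^3\dd\nu_n\le C/R$. It remains to integrate in $t$.
\end{proof}

\begin{lemma}[Covariances]\label{le:cov}
Let $\tau=1/(4\pi n)$. Uniformly over $p,q\in S$, $s,s'\in[0,1]$, and $h$ in bounded subsets of $C^3$,
\begin{gather*}
\Cov\bigl(L_n(P_sg_p),L_n(P_{s'}g_q)\bigr)=-\frac1{2\tau}\int_0^\tau g^{(s+s'+u)}(p,q)\dd u+o(1),\\
\Cov\bigl(L_n(h),L_n(g_p)\bigr)=-\frac12\Bigl(h(p)-\int h\dd\nu\Bigr)+o(1),\qquad\Var L_n(h)=\frac1{4\pi}\int\nabla h\cdot\nabla h\dd\nu+o(1).
\end{gather*}
\end{lemma}

\begin{proof}
For a determinantal projection process,
\begin{equation}\label{eq:covformula}
\Cov(L_n(f_1),L_n(f_2))=\frac12\iint(f_1(x)-f_1(y))(f_2(x)-f_2(y))|K_n(x,y)|^2\dd\nu(x)\dd\nu(y).
\end{equation}
By \eqref{eq:modulus} and \eqref{eq:heat}, $|K_n|^2=n\mathsf p_\tau+O(n^{3/2}\e^{-c\delta})$. By \eqref{eq:gs}, each function in the statement is the sum of an $(M,1)$-slow function and a function bounded in $L^2(\nu_n)$; for $s<\eps^2$, the slow part of $P_sg_p$ is $P_{\eps^2}g_p$. Each of them thus satisfies
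\[
\iint|f_i(x)-f_i(y)|^2\e^{-c\delta(x,y)}\dd\nu_n(x)\dd\nu_n(y)\le C\log n.
\]
By the Cauchy--Schwarz inequality, \eqref{eq:covformula} equals $n\int f_1(1-P_\tau)f_2\dd\nu+O(n^{-1/2}\log n)$. The three formulas follow from $1-P_\tau=-\int_0^\tau\Delta P_u\dd u$ and $\Delta g_p=2\pi(\delta_p-1)$.
\end{proof}

\section{Multiplicative chaos : proof of Theorem \ref{th:GMC}}\label{se:GMC}

We use the truncated second moment method of Berestycki \cite{Beres}, which was adapted to asymptotically Gaussian fields in \cite{LOS,CFLW}. Set
\[
X_s(x)=L_n(P_sg_x)-\E L_n(P_sg_x),\qquad\mathcal M_s(x)=\frac{\e^{\gamma X_s(x)}}{\E(\e^{\gamma X_s(x)})},\qquad Y_l=X_{\e^{-2l}}.
\]
Let $\chi$ be continuous on $S$. For fixed $s>0$, Theorem \ref{th:FH} shows that the finite-dimensional laws of $\mathcal M_s$ converge to their Gaussian counterparts. So does $\E|\mathcal M_s(x)-\mathcal M_s(y)|^2$, uniformly in $x,y$. Using Riemann sums, $\int\chi\mathcal M_s\dd\nu$ thus converges in law to $\int\chi\e^{\gamma\mathsf X_s-\frac{\gamma^2}2\Var\mathsf X_s}\dd\nu$. It is therefore enough to prove
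\begin{equation}\label{eq:goal}
\lim_{s\to0}\limsup_{n\to\infty}\E\Bigl|\int\chi(\mathcal M_0-\mathcal M_s)\dd\nu\Bigr|=0.
\end{equation}

\emph{Step 1. Gaussian upper bounds.} By Lemma \ref{le:cov} and \eqref{eq:gs},
\begin{equation}\label{eq:logcov}
\Cov(X_s(x),X_{s'}(y))=-\tfrac12\log\bigl(d(x,y)+\sqrt{s+s'}+\eps\bigr)+O(1).
\end{equation}
Fix a large constant $R$, and let $l_n=\lfloor\log(\sqrt n/R)\rfloor$. Let $s,s'\in\{0\}\cup[R^2/n,1]$, $0\le l\le l_n$ and $|\lambda|\le\gamma$. We claim that the expectations of
\[
\mathcal M_s(x)\e^{\lambda Y_l(x)}\qquad\text{and}\qquad\mathcal M_s(x)\mathcal M_{s'}(y)\e^{\lambda Y_l(x)}
\]
are at most $C$ times their values for a centered Gaussian field with the same covariance.

For the denominators, $\Theta_n(\gamma P_sg_x)\ge c$, by \eqref{eq:Theta} if $s=0$ and by Lemma \ref{le:szego} otherwise. For the numerators, split the unsmoothed singularities as in \eqref{eq:split}. By \eqref{eq:gs}, $\phi$ is $(M,R)$-slow with $M$ independent of $R$, so $\Theta_n(\phi)\le2$. The function $w$ is nonpositive, and it is bounded in $L^1(\nu_n)$ and $L^2(\nu_n)$. Hence \eqref{eq:Lambda} is bounded, by Hadamard's inequality and \eqref{eq:covformula}, without any separation of $x$ and $y$. This proves the claim.

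\emph{Step 2. Barrier.} Since $\gamma^2<8$, we can choose $\alpha\in(\gamma,2\gamma)$ such that
\[
\theta:=\frac{\gamma^2}2-\frac{(2\gamma-\alpha)^2}4<2.
\]
Let $E_{a,b}(x)$ be the event that $Y_l(x)\le\alpha l/2$ for all integers $a\le l\le b$. Fix $a$ and write $E(x)=E_{a,l_n}(x)$. Step 1 with $\lambda=\alpha-\gamma$ and Markov's inequality give
\begin{equation}\label{eq:barrier}
\E\bigl(\mathcal M_s(x)\mathbf 1_{Y_l(x)>\alpha l/2}\bigr)\le C\e^{-(\alpha-\gamma)^2l/4}.
\end{equation}
Inserting $\mathbf 1_{E(x)}$ in the integral in \eqref{eq:goal} therefore costs at most $C\e^{-ca}$, uniformly in $s$ and $n$.

\emph{Step 3. Domination.} Let
\[
I_n(s,s';x,y)=\E\bigl(\mathcal M_s(x)\mathcal M_{s'}(y)\mathbf 1_{E(x)\cap E(y)}\bigr),\qquad r=d(x,y)+\sqrt{s+s'}+\eps.
\]
If $r>\e^{-a}$, Step 1 gives $I_n\le C_a$. Otherwise, choose $l\in[a,l_n]$ with $\e^{-l}$ comparable to $r$. The covariances between $X_s(x)$, $X_{s'}(y)$ and $Y_l(x)$ are then all $l/2+O(1)$. We use $\mathbf 1_{E(x)}\le\e^{-\lambda(Y_l(x)-\alpha l/2)}$ with $\lambda=2\gamma-\alpha$. Step 1 gives
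\[
I_n\le C\exp\Bigl(\frac l2\Bigl(\gamma^2-2\lambda\gamma+\frac{\lambda^2}2+\lambda\alpha\Bigr)\Bigr)=C\e^{\theta l}.
\]
In both cases $I_n\le C_ad(x,y)^{-\theta}$, which is integrable on $S\times S$.

\emph{Step 4. Limit off the diagonal.} Fix $x\ne y$ and $b>a$. The argument for \eqref{eq:barrier} still applies with the extra factor $\mathcal M_{s'}(y)$, with a constant depending on $d(x,y)$. Replacing $E$ by $E_{a,b}$ thus changes $I_n$ by at most $C_{x,y}\e^{-cb}$.

Now fix $s,s'\ge0$ and apply Theorem \ref{th:FH}. The measure $\mathcal M_s(x)\mathcal M_{s'}(y)\P$ has limiting mass $\exp(-\frac{\gamma^2}2g^{(s+s')}(x,y))$. Under its normalization, the Laplace transform of $(Y_l(x),Y_l(y))_{a\le l\le b}$ converges to that of a Gaussian vector, whose coordinates have positive variances. The covariance of this vector does not depend on $(s,s')$, while its mean and the limiting mass are continuous at $(0,0)$. Letting $n\to\infty$, then $s\to0$, then $b\to\infty$, we get
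\[
\lim_{s\to0}\limsup_{n\to\infty}\bigl|I_n(0,0;x,y)-I_n(0,s;x,y)-I_n(s,0;x,y)+I_n(s,s;x,y)\bigr|=0.
\]
By Step 3 and Fatou's lemma, the second moment of $\int\chi\mathbf 1_E(\mathcal M_0-\mathcal M_s)\dd\nu$ vanishes in the same double limit. Letting $a\to\infty$ in Step 2 gives \eqref{eq:goal}. \qed

\section{Discussion about the remaining questions}

For $\beta\ne2$, we do not prove that the bounded ratio in Theorem \ref{th:beta}(ii) converges, and we do not obtain the analogue of Theorem \ref{th:GMC}, which is conjectured for planar gases in \cite{BDHK}. Both seem to require the decorrelation of microscopic observables at distant points, and Section \ref{se:beta} gives no information on this. Our proofs also use the absence of boundary, in the maximum principle of Lemma \ref{le:field} and in the decay \eqref{eq:decay}, so they do not cover planar droplets as they stand. Finally, we have not considered ratios of non-Gaussian matrices, for which we refer to \cite[Th.~1.7]{CGX}.

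{\footnotesize
\begin{thebibliography}{99}
\bibitem{Ameur} Y. Ameur. A localization theorem for the planar Coulomb gas in an external field. \emph{Electron. J. Probab.} 26, 2021.
\bibitem{AS} S. Armstrong and S. Serfaty. Local laws and rigidity for Coulomb gases at any temperature. \emph{Ann. Probab.} 49, 2021.
\bibitem{Basor} E. Basor. A localization theorem for Toeplitz determinants. \emph{Indiana Univ. Math. J.} 28, 1979.
\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, and H.-T. Yau. The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. \emph{Adv. Theor. Math. Phys.} 23, 2019.
\bibitem{Beres} N. Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.} 22, 2017.
\bibitem{Berman} R. Berman. Sharp asymptotics for Toeplitz determinants and convergence towards the Gaussian free field on Riemann surfaces. \emph{Int. Math. Res. Not.}, 2012.
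\bibitem{BDHK} P. Bourgade, G. Dubach, L. Hartung, and A. Keles. Fisher--Hartwig asymptotics for non-Hermitian random matrices. arXiv:2512.09123.
\bibitem{BF} P. Bourgade and H. Falconet. Liouville quantum gravity from random matrix dynamics. arXiv:2206.03029.
\bibitem{CGX} D. Chafa\"i, D. Garc\'ia-Zelada, and Y. Y. Xu. Singular central limit theorems for the spherical ensemble and beyond. arXiv:2606.00330.
\bibitem{Chavel} I. Chavel. \emph{Eigenvalues in Riemannian geometry}. Academic Press, 1984.
\bibitem{CL} G. Cipolloni and B. Landon. Gaussian multiplicative chaos for i.i.d. matrices. arXiv:2605.29962.
\bibitem{CFLW} T. Claeys, B. Fahs, G. Lambert, and C. Webb. How much can the eigenvalues of a random Hermitian matrix fluctuate? \emph{Duke Math. J.} 170, 2021.
\bibitem{DLM} X. Dai, K. Liu, and X. Ma. On the asymptotic expansion of Bergman kernel. \emph{J. Differential Geom.} 72, 2006.
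\bibitem{GZ} D. Garc\'ia-Zelada. Concentration for Coulomb gases on compact manifolds. \emph{Electron. Commun. Probab.} 24, 2019. arXiv:1809.04231.
\bibitem{LLZ} G. Lambert, T. Lebl\'e, and O. Zeitouni. Law of large numbers for the maximum of the two-dimensional Coulomb gas potential. arXiv:2303.09912.
\bibitem{LOS} G. Lambert, D. Ostrovsky, and N. Simm. Subcritical multiplicative chaos for regularized counting statistics from random matrix theory. \emph{Comm. Math. Phys.} 360, 2018.
\bibitem{LS} T. Lebl\'e and S. Serfaty. Fluctuations of two dimensional Coulomb gases. \emph{Geom. Funct. Anal.} 28, 2018.
\bibitem{LY} P. Li and S.-T. Yau. On the parabolic kernel of the Schr\"odinger operator. \emph{Acta Math.} 156, 1986.
\bibitem{MMbook} X. Ma and G. Marinescu. \emph{Holomorphic Morse inequalities and Bergman kernels}. Birkh\"auser, 2007.
\bibitem{MM} X. Ma and G. Marinescu. Exponential estimate for the asymptotics of Bergman kernels. \emph{Math. Ann.} 362, 2015.
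\bibitem{Mermin} N. D. Mermin. Crystalline order in two dimensions. \emph{Phys. Rev.} 176, 1968.
\bibitem{Pei} L. Peilen. On the maximum of the potential of a general two-dimensional Coulomb gas. arXiv:2403.00670.
\bibitem{RV} B. Rider and B. Vir\'ag. Complex determinantal processes and $H^1$ noise. \emph{Electron. J. Probab.} 12, 2007.
\bibitem{SS} M. Schiffer and D. C. Spencer. \emph{Functionals of finite Riemann surfaces}. Princeton University Press, 1954.
\bibitem{Ser} S. Serfaty. Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59, 2023.
\bibitem{Shamov} A. Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270, 2016.
\bibitem{Thoma1} E. Thoma. Overcrowding and separation estimates for the Coulomb gas. arXiv:2210.05902.
\bibitem{Thoma2} E. Thoma. A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits. arXiv:2501.02733.
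\bibitem{WW} C. Webb and M. D. Wong. On the moments of the characteristic polynomial of a Ginibre random matrix. \emph{Proc. Lond. Math. Soc.} 118, 2019.
\end{thebibliography}
}

\end{document}
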